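\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\sd}{\mathsf d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Illposedness of the focusing modified Benjamin-Ono equation on the line below $H^{1/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
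We prove that the focusing modified Benjamin-Ono equation on the real line is illposed in $H^s$ for every $s<1/2$. For a dense set of data there are two different solutions, both of which are limits of smooth solutions. Thus the exponent $1/2$ of Kenig and Takaoka \cite{KT} is the exact threshold, although the scaling exponent is $0$. We build a cascade from infinite frequency, in which modulational instability amplifies a signal and a resonant collision of five waves passes it to a lower frequency.
\end{abstract}

\section{Introduction}

We study real-valued solutions of the Cauchy problem
\begin{equation}\label{mBO}
u_t+\cH u_{xx}=(u^3)_x,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where $\cH$ is the Hilbert transform, with symbol $-i\sgn\xi$. This is the cubic analogue of the model of Benjamin \cite{Be} and Ono \cite{O}. Its sign is the focusing one: smooth solutions conserve
\[
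\int u^2\,dx\quad\text{(mass)},\qquad \int\frac12u\cH u_x-\frac14u^4\,dx\quad\text{(Hamiltonian)}.
\]

The scaling $u\mapsto c^{1/2}u(c^2t,cx)$ preserves the $L^2$-norm. Kenig and Takaoka \cite{KT} proved local wellposedness in $H^s$ for $s\ge1/2$ and for either sign of the nonlinearity. They suggested that this exponent is optimal, because the solution map is not $C^3$ below it. Lack of smoothness, however, only excludes a proof by iteration. We show that wellposedness itself fails.

\begin{theorem}\label{main}
Let $1/3\le s<1/2$. There is a dense set of data $u_0\in H^s$ for which one can find $T>0$ and two sequences $u_n^+,u_n^-$ of $H^\infty$-solutions on $[0,T]$ with the following properties.
\begin{itemize}
\item[(i)] For every $s'<1/2$, we have $u_0\in H^{s'}$ and $u_n^\pm(0)\to u_0$ in $H^{s'}$.
\item[(ii)] The sequences $u_n^\pm$ are bounded in $C([0,T];H^s)$. They converge in $C([0,T];H^s_{\rm loc})$ to distributional solutions $u^\pm\in C([0,T];H^s)$ of \eqref{mBO}.
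\item[(iii)] $u^+(t_k)\ne u^-(t_k)$ along a sequence $t_k\downarrow0$.
\end{itemize}
\end{theorem}

\begin{remark}
(i) The data may be arbitrarily small, and they are almost half a derivative more regular than scaling requires.

(ii) Both solutions are limits of classical ones. Hence no choice of a uniqueness class can restore wellposedness.

(iii) The focusing sign is essential to the proof. We make no claim about the defocusing equation.
\end{remark}

Combining Theorem \ref{main} with \cite{KT} determines the range of wellposedness.

\begin{corollary}\label{cor}
The problem \eqref{mBO} is locally wellposed in $H^s(\R)$ if and only if $s\ge1/2$. More precisely, let $s<1/2$, let $O\subset H^s$ be open and nonempty, and suppose that the $H^\infty$-solutions with data in $O$ exist on $[0,T]$. Then the solution map has no continuous extension from $O$ to $\mathcal D'((0,T)\times\R)$.
\end{corollary}

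Before \cite{KT}, local wellposedness was obtained for $s\ge1$ by Kenig and Koenig \cite{KK}, and for $s>1/2$ by Molinet and Ribaud \cite{MR2}, who used the gauge transformation of Tao \cite{Ta}. The failure of $C^3$-dependence is due to \cite{MR1}. Guo \cite{Gu} proved a priori $H^s$-bounds for $s>1/4$, and conjectured that the solution map extends continuously to that range.\footnote{See the introduction of the arXiv version. The equation there is $u_t+\cH u_{xx}=u^2u_x$, which becomes \eqref{mBO} when $u$ is replaced by $\sqrt3u$. This sign is called defocusing in that text.} Corollary \ref{cor} disproves the conjecture for \eqref{mBO}. The whole range $0\le s<1/2$ is listed as open in the recent paper \cite{By}. The Benjamin-Ono equation behaves differently. Its solution map is not uniformly continuous in $H^s$ for $s>0$ \cite{KTz}, but it is wellposed in the whole subcritical range \cite{KLV}.

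Our construction combines two mechanisms. A wave packet of frequency $N$ and amplitude $\lambda N^{-1/2}$, with $\lambda=N^\delta$, is small in $H^s$ for $s<1/2-\delta$. By the modulational instability \cite{BF}, its sidebands $N\pm\lambda$ grow like $e^{\lambda^2t}$. They therefore gain any prescribed power of $N$ in a short time. This alone would only affect the modulus of continuity, and on the line the packet quickly leaves every bounded set. We let it collide with three further packets, chosen so that the three, the carrier and one sideband resonate with frequency zero. The collision emits a low frequency wave of prescribed shape and of size about $N^{-9/2}$, whose sign is that of the sidebands. We take the emitted wave to be the sidebands of another packet of much lower frequency, and repeat. In the limit a choice of sign arrives from infinite frequency in finite time.

The idea that uncertainty can descend through infinitely many scales in finite time goes back to Lorenz \cite{Lo}. Nonuniqueness through a sequence of scales was proved by Palasek \cite{Pa} for a dyadic model and by Coiculescu and Palasek \cite{CP} for the Navier-Stokes equations, by a different mechanism. We use multiphase expansions in the spirit of \cite{JMR}, carried to high order as in Grenier's work on instability \cite{Gr}.

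\begin{remark}
For the derivative nonlinear Schr\"odinger equation, iteration also gives wellposedness for $s\ge1/2$ \cite{Tak}. That equation is integrable, and it is globally wellposed in $L^2(\R)$ \cite{HKNV}. Theorem \ref{main} shows that the analogy between the two equations ends at $H^{1/2}$. The nonzero coefficient in Lemma \ref{five} is what allows our signal to change frequency.
\end{remark}

The main analytic difficulty is that a packet remains unstable after its collision, and we have no description of its later evolution. It has mass about $N^{-1}$ and lies at distance about $N$ to the right. Heuristically, it acts back through the Hilbert transform with strength $N^{-5}$, which is only slightly below the signal. So errors must not grow much faster than the signal does, whereas the $L^2$ energy estimate allows twice the rate. We obtain the exact rate by combining Kato's smoothing effect \cite{Ka} with an estimate in $\dot H^{-1/2}$. This regularity is also the natural one for the linearized Benjamin-Ono equation, see \cite{IT}.

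For real $V$, let $\Gamma(V)$ be the least constant such that
\[
\Big|\int Vf\cH f\,dx\Big|\le\Gamma(V)\|f\|_{\dot H^{-1/2}}^2\qquad\text{for all real }f\in L^2\cap\dot H^{-1/2}.
\]
Put $\gamma=4+\frac1{20}$ and
\[
\|z\|_Z=\|\jb{x_+}^{-\gamma}z\|_2+\|P_{\le1}z\|_2,\qquad \operatorname{Res}U=U_t+\cH U_{xx}-(U^3)_x .
\]

\begin{proposition}\label{stab}
There is an absolute constant $C_0\ge100$ such that the following holds for large $N$ and $0<T\le1$. Let $u$ be an $H^\infty$-solution on $[0,T]$ with $\sup_t\|u(t)\|_6\le N$. Let $U\in C^1([0,T];H^\infty)$ be real, with
\[
|\partial_x^jU|\le N^3\jb{x/N}^{-5/4},\qquad j=0,1,2.
\]
Suppose that $z=u-U$ and $\varepsilon>0$ satisfy
\begin{gather*}
\|z(0)\|_Z+\|z(0)\|_2^{10}+\sup_t\|\operatorname{Res}U(t)\|_2\le\varepsilon,\\
\varepsilon_1:=N^{C_0}\varepsilon\exp\int_0^T\Gamma(3U^2)\,dt\le N^{-C_0}.
\end{gather*}
Then $\|z(t)\|_2\le\varepsilon_1^{1/10}$ on $[0,T]$.
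\end{proposition}

We finish with notation. We write $\|\cdot\|_p$ for the norm of $L^p(\R)$, and put $\jb x=(1+x^2)^{1/2}$, $x_+=\max(x,0)$. The spectrum of a function is the support of its Fourier transform, and $D_x$ has symbol $|\xi|$. Fix an even smooth function $0\le\psi\le1$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. The operator $P_{\le\nu}$ has symbol $\psi(2\xi/\nu)$. A letter $C$ in an exponent always denotes an absolute constant, which may change from line to line. Constants implicit in $\lesssim$ and $\sim$ do not depend on $N$.

\section{Modulation equations}\label{sec:mod}

Fix a large absolute constant $D$, and then a small absolute constant $\delta_0$. For $0<\delta\le\delta_0$ and large $N$ put
\begin{equation}\label{par}
\lambda=N^\delta,\quad\eta=\lambda^{-1/D},\quad K=\eta^{-1/D},\quad\nu=K^{1/D},\quad\beta=\lambda N^{-1/2},\quad\tau=N^{-1/200}.
\end{equation}
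The exponents $C$ below are independent of $D$ and $\delta$. We may therefore assume
\[
\nu^C\le K^{1/10},\qquad K^C\le\eta^{-1/10},\qquad\eta^{-C}\le\lambda^{1/10},\qquad\lambda^C\le\tau^{-1/10}.
\]
We first choose frequencies which have one resonance and no others. Let $\alpha_*=(1,1,1,-2)$ and $\kappa_4=1$.

\begin{lemma}\label{generic}
There are $0<\kappa_1<\kappa_2<1<\kappa_3<2$ with
\[
\kappa_1+\kappa_2+\kappa_3=\kappa_1^2+\kappa_2^2+\kappa_3^2=2
\]
such that the following holds for $\alpha\in\Z^4$. If $\sum\alpha_j\kappa_j=0$, then $\alpha\in\Z\alpha_*$. If $(\sum\alpha_j\kappa_j)^2=\sum\alpha_j\kappa_j^2$, then $\alpha$ is congruent modulo $\alpha_*$ to $0$ or to a standard basis vector.
\end{lemma}

\begin{proof}
The two equations define a circle, and the inequalities hold on an arc ending at $(\frac13,\frac13,\frac43)$. For fixed $\alpha$, each relation holds either at finitely many points or on the whole circle. By countability it suffices to consider the latter case. The first assertion is then clear.

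The second relation is invariant under adding $\alpha_*$, so assume $\sum\alpha_j=1$. Evaluation at $(0,1,1)$, $(1,0,1)$, $(1,1,0)$ gives $\alpha_1,\alpha_2,\alpha_3\in\{0,1\}$. Thus $\alpha$ is a basis vector, or $\alpha_*$, or $(1,1,0,-1)$ up to a permutation of the first three entries. In the last case the relation reads $(1-\kappa_3)^2=1-\kappa_3^2$, which is not an identity.
\end{proof}

Put $\xi_4=N$ and
\[
\xi_j=\tfrac13(2N+\lambda)+(N^2+N\lambda-\tfrac12\lambda^2)^{1/2}(\kappa_j-\tfrac23)=\kappa_jN+O(\lambda),\qquad j=1,2,3.
\]
Then $\xi_1+\xi_2+\xi_3=2N+\lambda$ and $\xi_1^2+\xi_2^2+\xi_3^2=2N^2+2N\lambda$. Define the phases
\[
\theta_0=\lambda(x-2Nt),\qquad\theta_j=\xi_jx-\xi_j^2t\quad(1\le j\le4).
\]
A \emph{mode} is an element $m=(m_0,\alpha)$ of $\Z\times\Z^4$, with basis $e_0,\dots,e_4$. We write $|m|=\sum_{j=1}^4|\alpha_j|$, which ignores $m_0$, and
\[
m\cdot\theta=\xi(m)x-\omega(m)t,\qquad\Omega(m)=\xi(m)|\xi(m)|-\omega(m).
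\]
The resonance is the identity
\[
m_*\cdot\theta=0,\qquad m_*=e_1+e_2+e_3-2e_4-e_0 .
\]
There are three kinds of modes.
\begin{itemize}
\item The \emph{stationary} modes are $m=nm_*$, $n\in\Z$.
\item The \emph{free} modes of family $j\in\{1,\dots,4\}$ are $m=\pm e_j+nm_*+pe_0$ with $n,p\in\Z$. A free mode is \emph{resonant} if $j=4$ or $p=0$, and \emph{principal} if $n=0$.
\item All other modes are \emph{bound}.
\end{itemize}
Only finitely many modes will occur, independently of $N$. By Lemma \ref{generic}, $|\xi(m)|\gtrsim\lambda$ unless $m$ is stationary, and
\begin{equation}\label{den}
|\Omega(m)|\sim N\lambda\quad\text{($m$ free, not resonant)},\qquad|\Omega(m)|\gtrsim N|\xi(m)|\quad\text{($m$ bound)}.
\end{equation}
Indeed, $\Omega(e_j+nm_*+pe_0)=2p\lambda(\xi_j-N)+p^2\lambda^2$. A bound mode $nm_*+pe_0$ has $\xi=p\lambda$ and $|\Omega|\sim N\lambda$. The other bound modes have $|\xi|\sim N$ and $|\Omega|\sim N^2$. For these,
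\begin{equation}\label{vth}
\frac{N\xi(m)}{\Omega(m)}=\vartheta(\alpha)+O(\lambda/N),\qquad
\vartheta(\alpha)=\frac{\alpha\cdot\kappa}{(\alpha\cdot\kappa)|\alpha\cdot\kappa|-\sum\alpha_j\kappa_j^2}\in\R .
\end{equation}

We look for two approximate solutions of the form
\begin{equation}\label{ansatz}
U^\pm=\sum_m(\pm1)^{m_0}a_m(t,x)e^{im\cdot\theta},\qquad a_{-m}=\overline{a_m}.
\end{equation}
Let $(a^3)_m$ be the sum of $a_{m^1}a_{m^2}a_{m^3}$ over $m^1+m^2+m^3=m$. Both signs lead to the same system $\cR(a)=0$, where
\begin{gather*}
\cR_m(a)=\mathcal D_ma_m-(i\xi(m)+\partial_x)(a^3)_m,\\
\mathcal D_m=\begin{cases}\partial_t+\cH\partial_x^2,&m\text{ stationary},\\ \partial_t+i\Omega(m)+2|\xi(m)|\partial_x-i\sgn\xi(m)\,\partial_x^2,&\text{otherwise}.\end{cases}
\end{gather*}
Components with index $-m$ are always defined by conjugation.

Let $g$ and $F$ be real functions with spectrum in $[-\nu,\nu]$ such that
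\begin{equation}\label{gF}
|g|\le\nu\jb x^{-5/4},\qquad|F|\le\jb x^{-5/4}.
\end{equation}
Here $g$ is the low frequency background, and $F'$ is the shape to be emitted. As in \cite{Ta,KT}, the effect of $g$ on a high frequency wave is a gauge factor $e^{i\Phi}$, with $\Phi(x)=\frac32\int_{-\infty}^xg^2$. Write $y=x-2Nt$. The leading family $\mathfrak a$ has the components
\[
\mathfrak a_0=g,\qquad\mathfrak a_{e_4}=A:=3^{-1/2}\beta\psi(Ky)e^{i\Phi+i\lambda^2\psi(Ky)^2t}.
\]
Thus $(\partial_t+2N\partial_x)A=3iN(g^2+|A|^2)A$.

We define a model $\cL$ for the linearization at $\mathfrak a$. For resonant $m=e_j+nm_*+pe_0$, let
\begin{align*}
(\cL b)_m={}&(\partial_t+2\xi_j\partial_x+ip^2\lambda^2-3i\xi_jg^2)b_m\\
&-3iN\mathbf 1_{j=4}\big(2|A|^2b_m+A^2\overline{b_{2e_4-m}}\big).
\end{align*}
For stationary $m$ let $(\cL b)_m=\partial_tb_m$, and in the remaining cases let $(\cL b)_m=i\Omega(m)b_m$. In family $4$, substitute $b_m=e^{i\Phi+i\lambda^2\psi^2t}\tilde b_m$, where $\psi=\psi(Ky)$. On the pair $(\tilde b_m,\overline{\tilde b_{2e_4-m}})$ the operator $\cL$ becomes
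\begin{equation}\label{matrix}
\partial_t+2N\partial_x-\lambda^2\mathsf M_p,\qquad
\mathsf M_p=i\begin{pmatrix}\psi^2-p^2&\psi^2\\-\psi^2&p^2-\psi^2\end{pmatrix}.
\end{equation}
The Hermitian part of $\mathsf M_p$ has norm at most $1$, and $\mathsf M_0^2=0$. Where $\psi=1$, the vector $(1,-i)$ is an eigenvector of $\mathsf M_1$ with eigenvalue $1$. This is the modulational instability.

Finally we define the three additional packets and the sidebands. Fix a real $\psi_0\in C_c^\infty(-1,1)$ with $\int\psi_0=1$, and let
\[
\phi_1\big((1-\xi_1/N)x\big)=\psi(4x/K)e^{-i\Phi(x)}F(x),\qquad\phi_2=\phi_3=\psi(\cdot/K).
\]
The family $\mathfrak b$ has the components
\begin{equation}\label{frakb}
\begin{gathered}
\mathfrak b_{e_j}=\eta^2\beta e^{i\Phi}\phi_j(x-2\xi_jt),\qquad j=1,2,3,\\
\mathfrak b_{e_4+e_0}=\eta^2\beta\psi_0(Ky)e^{i\Phi+(1+i)\lambda^2t},\qquad\mathfrak b_{e_4-e_0}=i\,\mathfrak b_{e_4+e_0}.
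\end{gathered}
\end{equation}
It satisfies $\cL\mathfrak b=0$. The collision takes place near $(t,x)=(0,0)$.

\section{Preliminaries}

We use two known results. By \cite{KT}, data in $H^\infty$ have unique $H^\infty$-solutions on a time interval which depends only on the $H^{1/2}$-norm. The second result is the following bound.

\begin{lemma}[Guo \cite{Gu}]\label{guo}
Let $s>1/4$ and $M>0$. There are $T_*,C_*>0$ such that every real $H^\infty$-solution of \eqref{mBO} on $[0,T_*]$ with $\|u(0)\|_{H^s}\le M$ satisfies $\sup_t\|u(t)\|_{H^s}\le C_*\|u(0)\|_{H^s}$.
\end{lemma}

\begin{remark}\label{exist}
All smooth data of norm at most $M$ do have solutions on $[0,T_*]$. Otherwise let $T'\le T_*$ be the maximal time. For $T'/2<T''<T'$, rescale $[0,T'']$ to $[0,T_*]$. This does not increase the norm of the data, so Lemma \ref{guo} bounds $u$ in $H^s\subset L^4$ on $[0,T')$. The conservation laws then bound $u$ in $H^{1/2}$, which contradicts maximality.
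\end{remark}

In the next lemma the constant $1$ in front of $N\|b\|_\infty$ is essential.

\begin{lemma}\label{Gamma}
For real $V\in H^2$ we have $\Gamma(V)\lesssim\|\xi\hat V\|_1$. If $V=be^{2iNx}+\bar be^{-2iNx}$, then
\[
\Gamma(V)\le N\|b\|_\infty+C\int(N|\xi|+\xi^2)^{1/2}|\hat b(\xi)|\,d\xi .
\]
\end{lemma}

\begin{proof}
Write the positive frequency part of $f$ as $f_+=D_x^{1/2}h$. Then
\[
\int Vf\cH f=2\operatorname{Im}\int Vf_+^2,\qquad\|f\|_{\dot H^{-1/2}}^2=2\|h\|_2^2 .
\]
As a form in $\hat h$, the last integral has kernel a constant times $\hat V(-\xi-\xi')\sqrt{\xi\xi'}$, with $\xi,\xi'>0$. The first bound follows from $\sqrt{\xi\xi'}\le\xi+\xi'$. This also handles the term $be^{2iNx}$, in which only frequencies of $b$ below $-2N$ occur.

For the term $\bar be^{-2iNx}$ put $\zeta=\xi+\xi'-2N$ and $q(\xi)=\sqrt{\xi(2N-\xi)_+}$. Then
\[
|\sqrt{\xi\xi'}-q(\xi)|\le\sqrt{\xi|\zeta|}\le(2N|\zeta|+\zeta^2)^{1/2}.
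\]
So we may replace $\sqrt{\xi\xi'}$ by $q(\xi)$. The resulting form is $\int\bar be^{-2iNx}\,h\,q(D_x)h$, and $0\le q\le N$.
\end{proof}

The amplitude $a_m$ will have size at most about $\beta^{d(m)}$, where
\[
d(0)=0,\qquad d(m)=\begin{cases}5|n|+4,&m\ne0\text{ stationary},\\5|n|+1,&m\text{ free},\\|m|+2,&m\text{ bound}.\end{cases}
\]
When the packets are separated, only modes in the group
\[
\mathbb M_j=\{le_j+nm_*+pe_0:\ l,n,p\in\Z\}
\]
occur near the $j$-th one. On $\mathbb M_j$ we put $d_+(m)=\max(d(m),5|n|+3)$ for bound $m$, and $d_+(m)=d(m)$ otherwise.

\begin{lemma}\label{count}
Let $m=m^1+m^2+m^3$. Either let $\sd=d$ (the collision case), or let all $m^i$ lie in one $\mathbb M_j$ and $\sd=d_+$ (the separated case). Put $\Sigma=\sum_i\sd(m^i)$.
\begin{itemize}
\item[(a)] If $m$ is bound, then $\Sigma\ge\sd(m)-2$.
\item[(b)] If $m$ is free, then $\Sigma\ge d(m)$. Moreover $\Sigma\ge d(m)+2$, unless two of the $m^i$ vanish, or we are in the collision case and some $m^i$ is bound.
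\item[(c)] If $m$ is stationary, then $\Sigma\ge d(m)-2$, and $\Sigma\ge d(m)$ if all $m^i$ are stationary. In the separated case, $\Sigma\ge d(m)$ if some $m^i$ is bound, and $\Sigma\ge d(m)+1$ if no $m^i$ is stationary.
\end{itemize}
\end{lemma}

\begin{proof}
Stationary modes have $|m|=5|n|$, and free modes have $|m|=5|n|\pm1$. Hence $d(m^i)\ge|m^i|$ and $\Sigma\ge|m|$. If some $m^i$ is bound, then $\Sigma\ge|m|+2$. In the collision case this proves (a), and it proves (b) and (c) when some $m^i$ is bound.

In all remaining cases $n(m)=\sum n(m^i)$. This is clear in $\mathbb M_j$. In the collision case it holds because a sum of at most four signed basis vectors of $\Z^4$ lies in $\Z\alpha_*$ only if it vanishes. Now $\sd(m^i)-5|n(m^i)|$ equals $0$, $1$, $4$ for zero, free and nonzero stationary modes respectively. For bound modes in the separated case it is at least $3$.

If $m$ is not stationary, then some $m^i$ is not stationary, which gives (a). If $m$ is free and exactly two $m^i$ are not stationary, then one of them is bound, by parity. This gives (b). If $m$ is stationary, the number of nonstationary $m^i$ is $0$, $2$ or $3$, and in the last case one is bound, again by parity. This gives (c).
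\end{proof}

\begin{lemma}\label{five}
Let $\alpha$ run over the sums of the ten triples taken from the list $e_1,e_2,e_3,-e_4,-e_4$. Then $\sum\vartheta(\alpha)=1/\kappa_3$.
\end{lemma}

\begin{proof}
Let $k,k'$ be the two entries of $\kappa_1,\kappa_2,\kappa_3,-1,-1$ which are not in the triple. By the resonance,
\[
\vartheta=\frac{k+k'}{(k+k')|k+k'|-k|k|-k'|k'|}.
\]
This equals $\frac12(|k|^{-1}+|k'|^{-1})$ if $kk'>0$, and $-\frac12\min(|k|,|k'|)^{-1}$ if $kk'<0$. The pairs of equal sign contribute $\kappa_1^{-1}+\kappa_2^{-1}+\kappa_3^{-1}+1$. The others contribute $-\kappa_1^{-1}-\kappa_2^{-1}-1$.
\end{proof}

\section{Proof of Proposition \ref{stab}}

Put $V=3U^2$, $G=3Uz^2+z^3$ and $r=\operatorname{Res}U$, so that
\[
z_t+\cH z_{xx}=(Vz+G)_x-r .
\]
Let $\mu=N^a$, $\ell=\mu^4$ and $L=\mu^8$. The exponents $C$ do not depend on $a$, and we fix the absolute constant $a$ so that $N^C\le\mu^{1/2}$.

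Choose positive functions $\omega_1,\chi_1$ with spectrum in $[-\frac18,\frac18]$ such that
\[
\chi_1\sim\jb{x_+}^{-\gamma},\qquad\omega_1\sim\jb x^{-5/8}\ \ (x\le0),\qquad\omega_1\sim\jb x^{-\gamma-1/2}\ \ (x\ge0),
\]
and $|\partial_x^j\chi_1|\lesssim\chi_1$, $|\partial_x^j\omega_1|\lesssim\omega_1$. They are obtained by convolution with a nonnegative Schwartz function of small spectrum. Set
\begin{gather*}
\omega=\ell^{-1/2}\omega_1(x/\ell)+L^{-1/2}\omega_1(x/L),\qquad\varphi=\int_x^\infty\omega^2,\\
\chi=\chi_1(x/L),\qquad\rho=\jb{x_+/L}^{-4}.
\end{gather*}
Then
\begin{equation}\label{weights}
\varphi\sim\chi^2,\qquad\omega\lesssim\chi\lesssim\rho,\qquad\chi\lesssim\ell^{1/2}\jb x\omega,\qquad\varphi\jb x^{-5/4}\le\mu^C\omega^2 .
\end{equation}

Let $P$ have symbol $\psi(\ell\xi)$, and split $z=v+w$ with $v=Pz$. The spectra of the weights $\omega,\varphi,\chi$ are so small that multiplying $w$ by them does not mix positive and negative frequencies. The products have spectrum in $|\xi|\ge1/(2\ell)$. Let $Q\ge0$ be the Fourier multiplier with
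\[
Q(\xi)^2=\mu^6|\xi|^{-1}\psi(\xi/\mu^7)\mathbf 1_{|\xi|\ge1/(2\ell)}.
\]
Thus $Q\lesssim\mu^5$ and $|\xi|Q\lesssim\mu^{13/2}$. Define
\begin{gather*}
E^2=\int\varphi w^2+\|Q(\chi w)\|_2^2,\qquad B=\|\rho v\|_\infty+\|\rho\cH v_{xx}\|_\infty,\\
Y^2=E^2+\mu^{12}B^2,\qquad\cE(t)=\mu^{50}\varepsilon\exp\Big(C_1t+\int_0^t\Gamma(V)\Big).
\end{gather*}
If $C_0$ is large in terms of $a$, then $\cE\le\varepsilon_1$ and $\mu^C\cE^{1/40}\le1$. Also $Y(0)\lesssim\mu^5L^\gamma\varepsilon$, so $Y(0)\le\cE(0)/2$. We shall find an absolute constant $C_1$ such that, as long as $Y\le\cE$,
\begin{equation}\label{boot}
\|z\|_2\le\cE^{1/10},\qquad\frac d{dt}Y^2\le2\Gamma(V)Y^2+C_1\cE^2\quad\text{a.e.}
\end{equation}
The function $Y^2$ is Lipschitz, so Gronwall's inequality then gives $Y^2\le\cE^2/2$. The proposition follows by continuity.

\subsection{Unweighted bounds.}

We have $\|z\|_2^2=\|u\|_2^2-\|U\|_2^2-2\int zU$. The first term is constant, and the second varies by at most $N^C\varepsilon$. Splitting the third at $x=L\cE^{-1/6}$, we get
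\[
\Big|\int zU\Big|\le N^C\big(\cE^{1-\gamma/6}+\cE^{1/8}\|z\|_2\big).
\]
Using this at times $0$ and $t$ gives $\|z(t)\|_2\lesssim\varepsilon^{1/10}+N^C\cE^{1/8}$. This proves the first part of \eqref{boot}.

By interpolation with the $L^6$-bound, $\|z\|_4^2\le N^C\cE^{1/20}$. Since $G=(v+w)(3Uz+z^2)$, it follows that $\|\chi G\|_1\le N^C\cE^{1+1/20}$. For $x\le L\cE^{-1/3}$ we have $\rho\lesssim\cE^{-1/60}\chi$, and for larger $x$ we have $\rho\le\cE^{4/3}$. Together with the decay of $V$, this yields
\begin{equation}\label{Gbound}
\|\rho G\|_1\le N^C\cE^{1+1/30},\qquad\|\rho Vz\|_1\le N^C\cE .
\end{equation}

\subsection{The contribution of $B$.}

Since $\cH^2=-1$,
\begin{align*}
v_t&=-\cH v_{xx}+P\partial_x(Vz+G)-Pr,\\
(\cH v_{xx})_t&=v_{xxxx}+P\cH\partial_x^3(Vz+G)-P\cH r_{xx}.
\end{align*}
The kernels of $P\partial_x$ and of $P\cH\partial_x^3=-PD_x^3$ are $O(\ell^{-2}\jb{x/\ell}^{-4})$. Moreover $\rho(x)\lesssim\rho(x')\jb{(x-x')/\ell}^4$, and $\|\rho\partial_x^jv\|_\infty\lesssim B$ because $v$ has bounded spectrum. Hence
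\begin{equation}\label{Bdot}
\mu^6B'\lesssim\mu^6\big(B+\ell^{-2}\|\rho(Vz+G)\|_1+\varepsilon\big)\lesssim\cE .
\end{equation}

\subsection{The contribution of $\int\varphi w^2$.}

The equation for $w$ is
\[
w_t+\cH w_{xx}=(Vw)_x+(1-P)G_x+f,\qquad f=(Vv)_x-P(Vz)_x-(1-P)r .
\]
We have $B\le\mu^{-6}\cE$ and $\|\chi Ph_x\|_2\lesssim\ell^{-3/2}\|\chi h\|_1$ for every $h$. Therefore
\begin{equation}\label{fbound}
\|\chi f\|_2\le N^C\mu^{-6}\cE .
\end{equation}

On positive frequencies $\cH\partial_x^2=-i\partial_x^2$. The local mass identity for the Schr\"odinger equation and the spectral properties of the weights give the exact formula
\[
-2\int\varphi w\cH w_{xx}=-2\cK,\qquad\cK:=\|D_x^{1/2}(\omega w)\|_2^2 .
\]
Note that $\|\omega w\|_{H^{1/2}}^2\lesssim\cK+E^2$ and $\|\chi w\|_{H^{-1/2}}\lesssim\mu^{-3}E$.

The potential contributes $\int Ww^2$ with $W=\varphi V_x-\varphi'V$. By \eqref{weights}, the function $W/(\omega\chi)$ and its derivative are bounded by $N^C\mu^2$. Thus
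\[
\Big|\int Ww^2\Big|\le N^C\mu^2\|\omega w\|_{H^{1/2}}\|\chi w\|_{H^{-1/2}}\le\tfrac12(\cK+\cE^2).
\]

For the nonlinear term we write
\[
\int\varphi w(1-P)G_x=\int\varphi zG_x+\int(\varphi v)_xG-\int\varphi wPG_x .
\]
The last two integrals are $O(\cE\|\rho G\|_1)=O(\cE^2)$. Integration by parts removes the derivative from $z$ in the first:
\[
\int\varphi zG_x=\int(\varphi U_x-2\varphi'U)z^3-\frac34\int\varphi'z^4 .
\]
By \eqref{weights} this is at most
\[
\mu^C(\|z\|_2+\|z\|_4^2)\|\omega z\|_4^2\le\mu^C\cE^{1/20}(\cK+\cE^2).
\]
Here we used Sobolev's inequality for $\omega w$, and $\|\omega/\rho\|_4\le\mu^C$ for $\omega v$. Altogether
\begin{equation}\label{L2dot}
\frac d{dt}\int\varphi w^2\lesssim\cE^2 .
\end{equation}

\subsection{The contribution of $\|Q(\chi w)\|_2^2$.}

The function $\tilde w=\chi w$ solves $\tilde w_t+\cH\tilde w_{xx}=(V\tilde w)_x+\tilde f$, where
\[
\tilde f=-\chi'Vw+\cH\big(2(\chi'w)_x-\chi''w\big)+\chi f+\chi(1-P)G_x .
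\]
Each derivative of $\chi$ gains $\mu^{-8}$. The operators $Q$ and $Q\partial_x$ map $L^1$ to $L^2$ with norm at most $\mu^C$. So \eqref{Gbound} and \eqref{fbound} give
\[
\|Q\tilde f\|_2\le N^C(\mu^{-3}+\mu^{-3/2}+\mu^{-1})\cE+\mu^C\|\rho G\|_1\lesssim\cE .
\]
Let $S=\cH(1-\psi(D_x/\mu^7))$. The main term is
\[
2\int Q^2\tilde w\,(V\tilde w)_x=2\mu^6\int V\tilde w\cH\tilde w-\mu^6\int\tilde w\,[V,S]\tilde w .
\]
The symbol of $S$ has Lipschitz constant $O(\mu^{-7})$. Hence the commutator has norm $O(\mu^{-7}\|\xi\hat V\|_1)$ on $L^2$, and its contribution is $O(\cE^2)$. Finally
\[
\mu^6\|\tilde w\|_{\dot H^{-1/2}}^2\le\|Q\tilde w\|_2^2+\mu^{-1}\|\tilde w\|_2^2\le E^2 .
\]
We conclude that $\frac d{dt}\|Q\tilde w\|_2^2\le2\Gamma(V)E^2+O(\cE^2)$. With \eqref{Bdot} and \eqref{L2dot}, this proves \eqref{boot} and Proposition \ref{stab}.\qed

\section{Approximate solutions}

We now construct one step of the cascade. With the parameters \eqref{par}, put
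\[
\sigma=12\sqrt3\,\kappa_3^{-1}\eta^8\lambda^5K^{-1}N^{-9/2}.
\]
Note that $KN^{-9/2}\le\sigma\le N^{-4}$.

\begin{proposition}\label{step}
Let $0<\delta\le\delta_0$, let $\Lambda\ge10$, and let $N$ be large in terms of $\delta$ and $\Lambda$. Let $1\le\lambda^2T\le\Lambda\log N$. Let $g,F$ be real, have spectrum in $[-\nu,\nu]$, and satisfy \eqref{gF}. Then there are real $U^\pm\in C^1([-T,\tau];H^\infty)$ with the following properties.
\begin{itemize}
\item[(i)] On $[-T,\tau]$ we have $\|\operatorname{Res}U^\pm\|_2\le N^{-\Lambda}$ and $|\partial_x^jU^\pm|\le N^{j+1}\jb{x/N}^{-5/4}$ for $j\le\Lambda$. Moreover
\[
\int_{-T}^\tau\Gamma(3(U^\pm)^2)\,dt\le\lambda^2T+2 .
\]
\item[(ii)] $\|U^\pm(-T)-g\|_{H^{1/2-3\delta}}\le\lambda^{-1/4}$, and $f=\frac12(U^+-U^-)(-T)$ satisfies
\[
|f|\le e^{-\lambda^2T}\mathbf 1_{|x|\le N},\qquad\|P_{\le1}f\|_2\le N^{-\Lambda}.
\]
\item[(iii)] $\|U^+(\tau)-U^-(\tau)\|_2\ge N^{-1}$, and $h^\pm=U^\pm(\tau)-(g\pm\sigma F')$ satisfies
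\[
\|h^\pm\|_Z+\|h^\pm\|_2^{10}\le\sigma K^{-1/2}.
\]
\end{itemize}
\end{proposition}

In the proof, $f=\cO(X)$ means that for all $k,k'\ge0$
\[
|(K^{-1}\partial_x)^k((NK)^{-1}\partial_t)^{k'}f|\le C'(\log N)^{C'}X .
\]
The constant $C'$ may depend on $k,k',\delta,\Lambda$ and on the stage of a finite iteration, but not on $N,T,g,F$. For instance, $g=\cO(\nu\jb x^{-5/4})$, $e^{i\Phi}=\cO(1)$ and $A=\cO(\beta)$. The finite sets of modes and the constants $M,M'$ below are uniform in the same sense.

\subsection{Classes of amplitudes.}

Define the tubes and the collision interval by
\[
\cT_j=\{|x-2\xi_jt|\le MK\},\qquad\cT=\bigcup_{j=1}^4\cT_j,\qquad I=\{|t|\le M'K/N\}.
\]
Here $M'$ is so large that the tubes are disjoint for $t\notin I$. On $\cT$ we have $|x|\le N$, and $|x|\lesssim K$ if $t\in I$. Hence
\begin{equation}\label{tube}
\beta^3\le\tau\jb x^{-5/4}\ \text{ on }\cT,\qquad1\le K^2\jb x^{-5/4}\ \text{ on }\cT\cap\{t\in I\}.
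\end{equation}

Consider a finite family of smooth functions $a_m=\overline{a_{-m}}$ on $[-T,\tau]\times\R$. We call it \emph{admissible} if, for some $M,M'$, the modes with nonzero amplitude are restricted as follows.
\begin{itemize}
\item Outside $\cT$ only stationary modes occur, and before $I$ only $m=0$ occurs there.
\item In $\cT_j$ before $I$, only modes in $\Z e_j$ occur if $j\le3$, and only modes in $\Z e_4+\Z e_0$ if $j=4$.
\item In $\cT_j$ after $I$, only modes in $\mathbb M_j$ occur.
\end{itemize}
At each point the allowed modes form a group, so products of admissible families are admissible.

Let $\sd=d$ for $t\in I$ and $\sd=d_+$ otherwise. Put
\[
\varpi_m=\begin{cases}e^{\lambda^2t},&m_0\ne0,\\1,&m_0=0,\end{cases}\qquad
\iota_m=\begin{cases}1,&m\text{ resonant},\\\lambda^{-1/2}\jb x^{-5/4},&m\text{ stationary},\\\lambda^{-1/2},&\text{otherwise}.\end{cases}
\]
Since $\lambda^2\tau\le1$, we have $\varpi_m\varpi_{m'}\lesssim\varpi_{m+m'}$, and $\varpi_m\sim1$ during and after $I$. Let $\cA_r$ be the class of admissible families with
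\[
a_m=\cO(\eta^r\iota_m\beta^{\sd(m)}\varpi_m).
\]
All these conditions persist when $M$ and $M'$ are enlarged. By \eqref{frakb}, $\mathfrak b\in\cA_2$.

We define $\cL^{-1}$ by imposing zero data in the differential equations. The data are imposed at $t=\tau$ for the mode $0$, and at $t=-T$ for all other stationary and resonant modes. This operator preserves admissibility. Indeed, the source for a resonant mode of family $j$ is supported in an enlarged $\cT_j$, and it is integrated along the rays $x-2\xi_jt=\mathrm{const}$.

Let $f$ be admissible and $X$ constant. For stationary $m$,
\begin{equation}\label{invS}
f_m=\cO\big(X(\lambda^2+N\mathbf 1_\cT)\jb x^{-5/4}\big)\ \Longrightarrow\ (\cL^{-1}f)_m=\cO(KX\jb x^{-5/4}),
\end{equation}
because a fixed $x$ lies in $\cT$ for a time $O(K/N)$. For resonant $m$, with the hypothesis imposed on both members of the pair in \eqref{matrix} if $j=4$,
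\begin{equation}\label{invR}
f_m=\cO\big(X\varpi_m(\lambda^2+N\jb x^{-5/4})\big)\ \Longrightarrow\ (\cL^{-1}f)_m=\cO(X\varpi_m).
\end{equation}
To see this, note that $\lambda^2+N\jb x^{-5/4}$ has integral $O(\log N)$ along rays. For $j\le3$ the gauge $e^{i\Phi}$ reduces $\cL$ to a pure transport operator. For $j=4$ we use \eqref{matrix}. If $n\ne0$, the source vanishes before $I$, and afterwards the propagator is bounded. If $n=p=0$, the propagator is $O(\log N)$, since $\mathsf M_0^2=0$. If $n=0\ne p$, it has norm at most $e^{\lambda^2(t-t')}$, which matches $\varpi_m$. By Duhamel's formula, each $y$-derivative of the propagator costs $O(K\log N)$. In both implications the time derivatives are read off from the equation.

\subsection{Construction of the amplitudes.}

\begin{lemma}\label{iter}
We have $\cL^{-1}\cR(\mathfrak a)\in\cA_3$. If $a,\tilde a\in\mathfrak a+\cA_2$ and $b=a-\tilde a\in\cA_r$, then
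\[
\cL^{-1}\big(\cR(a)-\cR(\tilde a)-\cL b\big)\in\cA_{r+1}.
\]
\end{lemma}

\begin{proof}
We start with the second assertion. Each cubic term has one factor from $b$ and two cofactors, each of which comes from $\mathfrak a$ or from $\cA_2$. In the notation of Lemma \ref{count}, it is $\cO(\nu^2\eta^r\beta^\Sigma\varpi_m)$. In addition, each factor not from $\mathfrak a$ brings its $\iota$, each cofactor from $\cA_2$ brings $\eta^2$, and each $g$ brings $\jb x^{-5/4}$.

\emph{Bound modes and nonresonant free modes.} By \eqref{den}, the linear terms gain $NK/|\Omega|\lesssim K/\lambda$. The cubic terms are multiplied by $O(\lambda^{-1})$ if $m$ is free, and by $O(N^{-1})=O(\lambda^{-2}\beta^2)$ if $m$ is bound. By Lemma \ref{count}(a),(b), they contribute $\cO(\nu^2\lambda^{-1}\eta^r\beta^{\sd(m)}\varpi_m)$. This suffices, since $\nu^2\lambda^{-1}\le\eta\lambda^{-1/2}$.

\emph{Stationary modes.} The kernel of $\cH\partial_x^2$ decays like $|x|^{-3}$. So this operator maps $\cO(\jb x^{-5/4})$ to $\cO(K^3\jb x^{-5/4})$. The linear term and the products of three stationary factors are therefore $\cO(K^C\eta^r\beta^{d(m)}\jb x^{-5/4})$. The other products are supported in $\cT$. By Lemma \ref{count}(c) and \eqref{tube}, they are $\cO(K^C\eta^r\beta^{d(m)-2}\jb x^{-5/4})$. Since $\beta^{-2}=N\lambda^{-2}$, we may apply \eqref{invS} with $X=K^C\lambda^{-2}\eta^r\beta^{d(m)}$.

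\emph{Resonant modes.} Let $m=e_j+nm_*+pe_0$. We verify the hypothesis of \eqref{invR} with $X=K^C\eta^{r+2}\beta^{d(m)}$. The linear terms omitted from $\cL$ are $\cO(K^C\lambda\eta^r\beta^{d(m)}\varpi_m)$. So is the error in replacing $i\xi(m)+\partial_x$ by $i\xi_j$. It remains to consider $N$ times a product which is not included in $\cL$.

Suppose first that $\Sigma<d(m)+2$. By Lemma \ref{count}(b) and \eqref{tube}, we may insert the factor $K^2\jb x^{-5/4}$. The product is not $g^2b_m$, so one of its factors brings $\lambda^{-1/2}$. This is enough.

If $\Sigma\ge d(m)+2$, then $N\beta^\Sigma\le\lambda^2\beta^{d(m)}$. We gain $\eta^2$ or $\lambda^{-1/2}$, unless both cofactors come from $\mathfrak a$ and the factor from $b$ is resonant. The only such product not included in $\cL$ is $|A|^2b_m$ with $j\le3$. It is supported in $I$, where \eqref{tube} gives the gain $K^2\lambda^2/N$.

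For $\cR(\mathfrak a)$, the first two cases apply with $r=0$, and give the factor $K^C\lambda^{-1}\le\eta^3\lambda^{-1/2}$. The only resonant components are
\[
\cR_{e_4}(\mathfrak a)=-iA_{xx}-3((g^2+|A|^2)A)_x=\cO(K^C\beta)
\]
and its conjugate, and \eqref{invR} applies with $X=K^C\lambda^{-2}\beta$.
\end{proof}

Put $a^{(2)}=\mathfrak a+\mathfrak b$ and $a^{(r+1)}=a^{(r)}-\cL^{-1}\cR(a^{(r)})$. Since $\cL\mathfrak b=0$, Lemma \ref{iter} gives inductively $a^{(r+1)}-a^{(r)}\in\cA_{r+1}$. Fix $r=r(\delta,\Lambda)$ with $\eta^r\le N^{-\Lambda-20}$, and let $a=a^{(r)}$. Then
\begin{equation}\label{final}
a\in\mathfrak a+\mathfrak b+\cA_3,\qquad a_0(\tau)=g .
\end{equation}
The family $\cR(a)=\cL(a^{(r)}-a^{(r+1)})$ is admissible and is $\cO(N^{-\Lambda-10}\jb x^{-5/4})$. It is absorbed by all error terms below. We define $U^\pm$ by \eqref{ansatz}.

\subsection{The emitted wave.}

\begin{lemma}\label{emit}
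$\|2\operatorname{Re}a_{m_*}(\tau)-\sigma F'\|_2\le\sigma K^{-3/5}$.
\end{lemma}

\begin{proof}
We work on $I\cup[0,\tau]$, where $\varpi_m\sim1$. At its left endpoint all stationary and free modes with $n\ne0$ vanish. By \eqref{tube}, the equation for $a_0$ gives $\partial_ta_0=\cO(K^C\jb x^{-5/4})$. Hence
\begin{equation}\label{a0}
a_0=g+\cO(\lambda^C\tau\jb x^{-5/4}).
\end{equation}

Collect the principal amplitudes in the Laurent polynomials $W_{\pm j}=\sum_pa_{\pm e_j+pe_0}\zeta^p$. For $m=(m_0,\alpha)$, let $\Pi_m$ be the coefficient of $\zeta^{m_0}$ in
\[
\prod_{\alpha_j>0}W_j^{\alpha_j}\prod_{\alpha_j<0}W_{-j}^{-\alpha_j}.
\]
It vanishes outside $I$ if $\alpha$ has two nonzero entries. Below, $c(\alpha)$ denotes various \emph{real} constants which depend only on $\alpha$.

\emph{Step 1: bound modes.} Let $|m|\in\{2,3\}$ and $t\in I$. In the products with $\Sigma=|m|$, every mode is zero or principal. The equation for $a_m$, together with \eqref{vth} and \eqref{a0}, gives
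\begin{equation}\label{bound}
a_m=N^{-1}c(\alpha)g^{3-|m|}\Pi_m+\cO(\lambda^C\tau\beta^{d(m)}).
\end{equation}
For $|m|=3$ the main term is $N^{-1}\vartheta(\alpha)$ times the sum of the products of three principal amplitudes in $(a^3)_m$.

We also need an observation. Suppose $|m|\le5$, and consider a product in $(a^3)_m$ which has a bound factor and $\Sigma=|m|+2$. Since $d(m^i)\ge|m^i|$, it has exactly one bound mode, its other two modes are zero or principal, and $\sum|m^i|=|m|$.

\emph{Step 2: free modes.} Let $m=\pm e_j+nm_*+pe_0$ with $|n|\le1$. By Lemma \ref{count}(b), a product with $\Sigma=d(m)$ is either $a_0^2a_m$, or occurs in $I$ and has a bound factor. In the second case $d(m)\ge|m|+2$, which forces $|m|=4$. By the observation, the bound mode $m'$ then has $|m'|\in\{2,3\}$, so \eqref{bound} applies. The products with larger $\Sigma$ are estimated by Lemma \ref{count}(b) and \eqref{tube}. We obtain
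\begin{equation}\label{free}
\big(\partial_t+2\xi_j\partial_x+i\Omega(m)\mp3i\xi_jg^2\big)a_m=ic(\alpha)\mathbf 1_{|m|=4}\,g\Pi_m+\cO(\lambda^C\tau\beta^{d(m)}\Theta).
\end{equation}
Here $\Theta=\tau^{-1}+N\jb x^{-5/4}$ has bounded integral along rays, and the error is supported in an enlarged $\cT_j$.

Let $\rho_j$ be the sum of $a_{m}a_{m_*-m}$ over the principal modes $m$ of family $j$. The modes $m$ and $m_*-m$ have opposite phases. So the terms with $\Omega$ and $g^2$ cancel in the equation for their product, and \eqref{free} gives
\[
(\partial_t+2\xi_j\partial_x)\rho_j=ic_jg\Pi_{m_*}+\cO(\lambda^C\tau\beta^7\Theta),\qquad c_j\in\R .
\]
Let $\rho_j^0$ solve this equation without the error and with zero data before $I$. Then $\rho_j-\rho_j^0=\cO(\lambda^C\tau\beta^7)$, and both functions are supported in an enlarged $\cT_j$. With $\mathcal G(x)=\int\Pi_{m_*}\,dt$, integration gives
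\begin{equation}\label{rho}
2\xi_j\int\rho_j^0\,dt=ic_j\int_{-\infty}^xg\,\mathcal G-\int_{-\infty}^x\rho_j^0(\tau).
\end{equation}
The last term is $\cO(\lambda^C\beta^7)$ and is supported in $x\gtrsim N\tau$.

\emph{Step 3: the mode $m_*$.} Here $d(m_*)=9$, and $\Sigma\ge7$ by Lemma \ref{count}(c). The products with $\Sigma=7$ and no bound factor add up to $6a_0\sum_j\rho_j$. Those with a bound mode $m'$ occur only in $I$, and the observation gives $3\le|m'|\le5$. If $|m'|=4$ then $m'$ would be free, and if $|m'|=5$ then $m'=m_*$. Thus $|m'|=3$.

If the five waves were distinct, each triple would contribute $6\cdot6\,\vartheta/N$ times the product of the five amplitudes. The repetition of $-e_4$ divides this by $2$. By Lemma \ref{five}, the total is $18(\kappa_3N)^{-1}\Pi_{m_*}$, up to the error from \eqref{bound}.

The term $\cH\partial_x^2a_{m_*}$ and the products of three stationary factors are $\cO(\lambda^C\beta^9\jb x^{-5/4})$, and they act for a time $O(\tau)$. All other errors are supported in the tubes. By Lemma \ref{count}(c) and \eqref{tube} they are $\cO(\lambda^C\tau\beta^7\jb x^{-5/4})$. Therefore
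\[
a_{m_*}(\tau)=\partial_x\int\Big(\frac{18}{\kappa_3N}\Pi_{m_*}+6g\sum_j\rho_j^0\Big)dt+\cO(\lambda^C\tau\beta^9\jb x^{-5/4}).
\]
Insert \eqref{rho}. The last term there is negligible, since $g$ has $H^1$-norm at most $\lambda^C(N\tau)^{-3/4}$ on its support. Up to an error of $L^2$-norm $\lambda^C\tau\beta^9\le\sigma/K$, we find
\begin{equation}\label{Re}
2\operatorname{Re}a_{m_*}(\tau)=\partial_x\Big(\frac{36}{\kappa_3N}\operatorname{Re}\mathcal G-6g\sum_j\frac{c_j}{\xi_j}\int_{-\infty}^xg\operatorname{Im}\mathcal G\Big).
\end{equation}

\emph{Step 4: evaluation of $\mathcal G$.} On $I$ we have $\lambda^2|t|\lesssim\lambda^2K/N$. By \eqref{frakb} and \eqref{final},
\[
\Pi_{m_*}=\frac2{\sqrt3}\eta^8\beta^5e^{i\Phi}\psi_0(Ky)\prod_{j=1}^3\phi_j(x-2\xi_jt)+\cO(\eta^9\beta^5).
\]
Here we also used that nonresonant principal amplitudes carry the factor $\lambda^{-1/2}$. Now $x-2\xi_jt=(1-\xi_j/N)x+(\xi_j/N)y$. So the factors $\phi_2$ and $\phi_3$ equal $1$ on the support of the main term. The factor $\phi_1$ is the function $\psi(4\,\cdot/K)e^{-i\Phi}F$, translated by $O(|y|)=O(1/K)$. Integrating with $|dt|=dy/(2N)$, we obtain
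\[
\mathcal G=\frac{\eta^8\beta^5}{\sqrt3NK}(F+\mathcal G_1),\qquad\|\mathcal G_1\|_{H^1}\le\nu^CK^{-3/4}+K^C\eta .
\]
Since $F$ is real, only $\mathcal G_1$ enters the second term of \eqref{Re}. The contribution of $F$ to the first term is exactly $\sigma F'$. This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{step}.}

For nonstationary $m$ we have $|\xi(m)|\gtrsim\lambda$, while a derivative of $a_m$ costs $K$. Hence the part of $a_m$ at frequencies above $|\xi(m)|/2$ is smaller than any power of $N^{-1}$ in every Sobolev norm. This bounds $P_{\le1}(a_me^{im\cdot\theta})$, and also the error in replacing $\cH$ by $-i\sgn\xi(m)$ in $\mathcal D_m$. The bound on $\operatorname{Res}U^\pm$ follows. The pointwise bounds follow from \eqref{final}.

For the bound on $\Gamma$, expand $3(U^\pm)^2$. Since $3N\|A\|_\infty^2=\lambda^2$, Lemma \ref{Gamma} gives
\[
\Gamma(3A^2e^{2i\theta_4}+3\bar A^2e^{-2i\theta_4})\le\lambda^2+1 .
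\]
To the remainder we apply the first bound of that lemma. A term $be^{i\xi x}$ contributes $O(\jb\xi\|b\|_{H^2})$. This is at most $K^C$ for $|A|^2$ and for two stationary factors. It is at most $K^CN\beta\jb{Nt}^{-5/4}$ if exactly one factor is stationary, and at most $K^C\lambda^2\eta^2$ for the other terms. All three bounds have time integral $o(1)$. This proves (i).

At $t=-T$, the only stationary mode is $0$, and $\|a_0-g\|_{H^1}\le K^2\lambda^{-1/2}$. Each other term of \eqref{ansatz} has $H^{1/2-3\delta}$-norm at most $KN^{1/2-3\delta}\beta=K\lambda^{-2}$. The function $f$ is the sum of the terms with $m_0$ odd. These are supported in $\cT_4$, with amplitudes $\cO(\beta e^{-\lambda^2T})$. This proves (ii).

At $t=\tau$, the sidebands in \eqref{frakb} contribute to $U^+-U^-$ a function of $L^2$-norm $\sim\eta^2\beta K^{-1/2}$, supported in an interval of length $2/K$. All other contributions have amplitudes $\cO(\eta^3\beta)$. This gives the lower bound in (iii).

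The stationary part of $U^\pm(\tau)$ is $g\pm2\operatorname{Re}a_{m_*}(\tau)+\cO(\beta^{14}\jb x^{-5/4})$, so Lemma \ref{emit} applies to it. The nonstationary part has $L^2$-norm at most $\lambda^2N^{-1/2}$, has negligible low frequencies, and is supported in $x\gtrsim N\tau$. Its $Z$-norm is therefore
\[
\lesssim\lambda^2N^{-1/2}(N\tau)^{-\gamma}\le N^{-4.52}\le\sigma/K .
\]
The tenth power of its $L^2$-norm is smaller still. This proves (iii).\qed

\section{Proof of Theorem \ref{main}}

Fix $s<s_1<1/2$ and a real Schwartz function $g_1$ with bounded spectrum. Such functions are dense in $H^s$, and we shall construct $u_0$ as close to $g_1$ as we wish.

\subsection{The sequence of scales.}

Put $R(\delta)=20C_0D^3/\delta$ and $\Lambda(\delta)=\lceil5R(\delta)\rceil$. Choose $N_0(\delta)$ so that for $N\ge N_0(\delta)$ Propositions \ref{stab} and \ref{step} hold with $\Lambda=\Lambda(\delta)$, and $\Lambda\log N\le\lambda$. Let $\delta_1=\min(\delta_0,(1/2-s_1)/3)$, and let $N_1\ge N_0(\delta_1)$ be large. Define
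\[
N_{k+1}=N_k^{R(\delta_k)},\qquad\delta_{k+1}=\begin{cases}\delta_k/2,&\text{if }N_{k+1}\ge N_0(\delta_k/2),\\\delta_k,&\text{otherwise}.\end{cases}
\]
Then $N_k\ge N_0(\delta_k)$ and $\delta_k\to0$. A subscript $k$ marks the parameters associated with $(N_k,\delta_k)$. We have
\begin{equation}\label{sep}
\nu_{k+1}\ge N_k^{10C_0},\qquad N_k^{-\Lambda_k}\le N_{k+1}^{-5}.
\end{equation}
Define $T_k$ by
\begin{equation}\label{Tk}
e^{-\lambda_k^2T_k}=N_k^{-2}\sigma_{k+1}.
\end{equation}
Then $1\le\lambda_k^2T_k\le\Lambda_k\log N_k$. The sums $\sum\lambda_k^{-1/4}$ and $\sum(T_k+\tau_k)$ converge, and they tend to zero as $N_1\to\infty$.

Let $F_1=0$. Given $g_k$ and $F_k$, let $U_k^\pm$ be the functions of Proposition \ref{step}, and write $U_k^\pm(-T_k)=\tilde g_k\pm f_k$. Put
\[
g_{k+1}=P_{\le\nu_{k+1}}\tilde g_k,\qquad F_{k+1}=\sigma_{k+1}^{-1}\partial_x^{-1}(P_{\le\nu_{k+1}}-P_{\le1})f_k .
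\]
The kernels of both multipliers are bounded in $L^1(\jb x^{5/4}dx)$, uniformly in $k$. By Proposition \ref{step} and \eqref{Tk},
\[
|g_{k+1}|\lesssim N_k^{9/4}\jb x^{-5/4},\qquad|F_{k+1}|\lesssim N_k^{-3/4}\jb x^{-5/4}.
\]
So \eqref{gF} holds at level $k+1$, and the construction continues. By \eqref{sep} and the bounds on $\Lambda_k$ derivatives, the part of $U_k^\pm(-T_k)$ removed by $P_{\le\nu_{k+1}}$ has $H^1$-norm at most $N_k^{-\Lambda_k}$. Hence
\begin{gather}
\|g_{k+1}\pm\sigma_{k+1}F_{k+1}'-U_k^\pm(-T_k)\|_2\lesssim N_{k+1}^{-5},\label{match}\\
\|g_{k+1}-g_k\|_{H^{1/2-3\delta_k}}\le2\lambda_k^{-1/4}.\nonumber
\end{gather}
It follows that $g_k$ and $U_k^\pm(-T_k)$ converge to one function $u_0$, in $H^{s'}$ for every $s'<1/2$. Moreover $\|u_0-g_1\|_{H^{s_1}}\to0$ as $N_1\to\infty$.

\subsection{The exact solutions.}

Let $u_n^\pm$ be the solution of \eqref{mBO} with $u_n^\pm(0)=U_n^\pm(-T_n)$. Then (i) holds. Apply Lemma \ref{guo} and Remark \ref{exist} in $H^{s_1}\subset L^6$, with $M=\|g_1\|_{H^{s_1}}+1$. The solutions exist and are uniformly bounded in $H^{s_1}$ on an interval $[0,T]$, where neither $T\le1$ nor the bound depends on $N_1$. For large $N_1$ we therefore have $\|u_n^\pm(t)\|_6\le N_1$ and $\sum(T_k+\tau_k)\le T$.

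Put $t_{n,k}=\sum_{i=k}^n(T_i+\tau_i)$ and $t_{n,n+1}=0$. We claim that
\begin{equation}\label{claim}
\|u_n^\pm(t_{n,k})-U_k^\pm(\tau_k)\|_2\le N_k^{-10},\qquad1\le k\le n .
\end{equation}
We use downward induction on $k$. Compare $u_n^\pm$ on $[t_{n,k+1},t_{n,k}]$ with the time translate of $U_k^\pm$. If $k=n$, the initial difference is zero. If $k<n$, then by \eqref{claim} for $k+1$ and by \eqref{match}, it equals $h_{k+1}^\pm$ up to $O(N_{k+1}^{-5})$ in $L^2$. In both cases, Proposition \ref{step} and \eqref{sep} show that the first smallness hypothesis of Proposition \ref{stab} holds with
\[
N=N_k,\qquad\varepsilon=\sigma_{k+1}K_{k+1}^{-1/3}.
\]
By Proposition \ref{step}(i), \eqref{Tk} and \eqref{sep},
\[
\varepsilon_1\le N_k^{C_0}\varepsilon e^{\lambda_k^2T_k+2}=e^2N_k^{C_0+2}K_{k+1}^{-1/3}\le N_k^{-C_0}.
\]
Since $C_0\ge100$, Proposition \ref{stab} gives \eqref{claim}.

By the equation, the sequences $u_n^\pm$ are also bounded in $C^1([0,T];H^{-2})$. After passing to a subsequence, they converge in $C([0,T];H^s_{\rm loc})$ to limits $u^\pm$. Since $H^s\subset L^6$, the limits solve \eqref{mBO} in distributions, with datum $u_0$. They are bounded in $H^{s_1}$ and Lipschitz in $H^{-2}$, hence continuous in $H^s$. This proves (ii).

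Finally, let $t_k=\sum_{i\ge k}(T_i+\tau_i)$, so that $t_k\downarrow0$. For fixed $k$, the functions $u_n^\pm(t_{n,k})$ converge weakly in $L^2$ to $u^\pm(t_k)$. Thus \eqref{claim} passes to the limit, and Proposition \ref{step}(iii) gives
\[
\|u^+(t_k)-u^-(t_k)\|_2\ge N_k^{-1}-2N_k^{-10}>0 .
\]
This proves (iii) and completes the proof of Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\ge1/2$ see \cite{KT}. For $s<1/2$, apply Theorem \ref{main} with the exponent $\max(s,1/3)$ to find a datum $u_0\in O$. A continuous extension would force $u^+=u^-$ on an interval starting at $t=0$, contrary to (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} T. B. Benjamin, Internal waves of permanent form in fluids of great depth, J. Fluid Mech. 29 (1967).

\bibitem{BF} T. B. Benjamin and J. E. Feir, The disintegration of wave trains on deep water. Part 1, J. Fluid Mech. 27 (1967).

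\bibitem{By} A. Byars, Dispersive decay for the modified Benjamin-Ono equation with small data, arXiv:2611.17444.

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data, arXiv:2503.14699.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, Comm. Pure Appl. Math. 53 (2000).

\bibitem{Gu} Z. Guo, Local well-posedness and a priori bounds for the modified Benjamin-Ono equation, Adv. Differential Equations 16 (2011), 1087--1137; arXiv:0807.3764.

\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c san, Global well-posedness for the derivative nonlinear Schr\"odinger equation in $L^2(\R)$, arXiv:2204.12548.

\bibitem{IT} M. Ifrim and D. Tataru, Well-posedness and dispersive decay of small data solutions for the Benjamin-Ono equation, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019).

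\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Resonant one dimensional nonlinear geometric optics, J. Funct. Anal. 114 (1993).

\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg-de Vries equation, Adv. Math. Suppl. Stud. 8 (1983).

\bibitem{KK} C. E. Kenig and K. D. Koenig, On the local well-posedness of the Benjamin-Ono and modified Benjamin-Ono equations, Math. Res. Lett. 10 (2003).

\bibitem{KT} C. E. Kenig and H. Takaoka, Global wellposedness of the modified Benjamin-Ono equation with initial data in $H^{1/2}$, Int. Math. Res. Not. (2006); arXiv:math/0509573.

\bibitem{KLV} R. Killip, T. Laurens and M. Vi\c san, Sharp well-posedness for the Benjamin-Ono equation, Invent. Math. 236 (2024).

\bibitem{KTz} H. Koch and N. Tzvetkov, Nonlinear wave interactions for the Benjamin-Ono equation, Int. Math. Res. Not. (2005); arXiv:math/0411434.

\bibitem{Lo} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, Tellus 21 (1969).

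\bibitem{MR1} L. Molinet and F. Ribaud, Well-posedness results for the generalized Benjamin-Ono equation with small initial data, J. Math. Pures Appl. 83 (2004).

\bibitem{MR2} L. Molinet and F. Ribaud, Well-posedness results for the generalized Benjamin-Ono equation with arbitrary large initial data, Int. Math. Res. Not. (2004).

\bibitem{O} H. Ono, Algebraic solitary waves in stratified fluids, J. Phys. Soc. Japan 39 (1975).

\bibitem{Pa} S. Palasek, Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model, arXiv:2407.06179.

\bibitem{Tak} H. Takaoka, Well-posedness for the one dimensional Schr\"odinger equation with the derivative nonlinearity, Adv. Differential Equations 4 (1999).

\bibitem{Ta} T. Tao, Global well-posedness of the Benjamin-Ono equation in $H^1(\R)$, J. Hyperbolic Differ. Equ. 1 (2004).

\end{thebibliography}

\end{document}
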